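\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\Db}{\mathfrak{Db}}
\newcommand{\fo}{\mathfrak o}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Wave front set and Sobolev filtration of holonomic distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the wave front set of a holonomic distribution on a complex
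manifold is its characteristic variety, with no regularity hypothesis, and that
Sobolev regularity defines a good filtration of the $\cD$-module it generates.

\smallskip\noindent\textsc{R\'esum\'e.}
Sans hypoth\`ese de r\'egularit\'e, le front d'onde d'une distribution holonome
sur une vari\'et\'e complexe est sa vari\'et\'e caract\'eristique, et les espaces
de Sobolev induisent une bonne filtration du $\cD$-module qu'elle engendre.
\end{abstract}
\keywords{Holonomic distribution, irregular singularity, wave front set,
stationary phase, Sobolev space}
\maketitle

\section*{Introduction}

This article applies Kashiwara's Hermitian duality \cite{Ka86} to locate and to
measure the singularities of a distribution $u$ that satisfies a holonomic system
of holomorphic differential equations on a complex manifold $X$. The dimension is
arbitrary and the system may be irregular. We prove two statements.
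\begin{enumerate}
\item[(A)] The $C^\infty$ and the analytic wave front sets of $u$ are both equal
to the characteristic variety of $\cD_Xu$ minus the zero section
(Corollary~\ref{cor:WF}).
\item[(B)] The sections of $\cD_Xu$ of a given Sobolev regularity form a coherent
sheaf, and these sheaves form a good filtration (Theorem~\ref{th:Sob}).
\end{enumerate}
In particular, a holonomic distribution of class $C^\infty$ is real analytic. The
function $e^{-1/x^2}$ shows that this fails on real manifolds. Both statements
rest on a stationary phase theorem. The oscillatory integrals of $u$ have
expansions of the shape found by Sabbah \cite{Sa06} for holonomic distributions
of one variable, and these expansions are nondegenerate: no part of the
characteristic cycle is lost by cancellation.

For regular systems, (A) is due to Andronikof \cite{An92} (see also
\cite[8.11.8]{Bj93}, and \cite{MFS} for the relative setting), and square
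integrable sections were studied by Barlet and Kashiwara \cite{BK86}. I know of
no earlier proof of (A) or (B) for irregular systems. For $u=1$, the
nondegeneracy goes back to Barlet \cite{Ba85}. The main outside input is the
Hermitian duality theorem, proved in general by Mochizuki. The Mellin transform is
used as in \cite{BM87,Sa06}, and the exponential twists as in Deligne's irregular
nearby cycles \cite{DMR}. Lemma~\ref{lem:Mellin} is a form, adapted to
Beilinson's construction \cite{Be87}, of the compatibility of Hermitian duality
with nearby cycles (see \cite{Sa02,Mo15}). We include its proof.

A holomorphic covector $\xi$ is identified with the real covector $2\re\xi$. In
coordinates, we use Lebesgue measure to test distributions on functions.

\section{Asymptotic expansion of oscillatory integrals}\label{sec:asympt}

Let $X$ be a complex manifold of dimension $n$ and $\Db_X$ its sheaf of
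distributions. A distribution is \emph{holonomic} if it is locally in the image of
a $\cD_X$-linear morphism from a holonomic module to $\Db_X$. The next theorem is
due to Kashiwara \cite{Ka86} for regular modules, to Sabbah \cite{Sa00} in
dimension one, and to Mochizuki \cite{Mo11} in general. It relies on the
resolution of turning points \cite{Ke11}; see also \cite[Ch.~12]{Sa13}.

\begin{theorem}[Hermitian duality]\label{th:dual}
The functor $C_X=\mathcal{H}om_{\cD_X}(\,\cdot\,,\Db_X)$ is an exact
anti-equivalence from holonomic $\cD_X$-modules to holonomic
$\cD_{\ov X}$-modules, with quasi-inverse $C_{\ov X}$.\qed
\end{theorem}

It follows that the image of a holonomic module in $\Db_X^r$ is holonomic. It
also follows that a sesquilinear pairing between holonomic modules which is
\emph{nondegenerate} (both kernels vanish) identifies each of them with the dual
of the other.

Fix a holonomic distribution $u$. The modules $M=\cD_Xu$ and $M'=\cD_X\ov u$ are
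holonomic, and they carry the nondegenerate pairing
\[
\kappa:M\otimes_\CC\ov{M'}\to\Db_X,\qquad \kappa(Pu,Q\ov u)=P\ov Q\,u .
\]
Put $\Lambda=\Char M\cup\Char M'$. From now on $X$ is a neighbourhood of $0$ in
$\CC^n$. Let $g$ be a holomorphic function such that $dg(x)\notin\Lambda$ for all
small $x\ne0$. Let $\mu$ (resp.\ $\mu'$) be the intersection number, over the
origin, of the graph of $dg$ with the characteristic cycle of $M$ (resp.\ $M'$).
For a germ of distribution $v$, set
\[
I_v(z)=\big\langle v,\ \chi\, e^{g/z-\ov g/\ov z}\big\rangle\qquad(z\in\CC^*),
\]
where $\chi$ is a test function with small support, equal to $1$ near $0$. A
function of $z$ is \emph{flat} if it and all its derivatives are $O(|z|^K)$ for
every $K$.

\begin{theorem}\label{th:main}
We have $\mu=\mu'$. There are an integer $q\ge1$ and a finite set
$\Phi\subset w^{-1}\CC[w^{-1}]$ with the following properties.
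\begin{enumerate}
\item For every $v\in\cD_X\cD_{\ov X}u$, the function $I_v(w^q)$ is, up to a flat
function, a finite sum
\[\tag{$*$}
\sum_{\varphi\in\Phi}\ \sum_{\beta\in\CC}\ \sum_{\ell\ge0}
f_{\varphi,\beta,\ell}(w)\,e^{\varphi-\ov\varphi}\,|w|^{2\beta}(\log|w|^2)^\ell,
\qquad f_{\varphi,\beta,\ell}\in C^\infty .
\]
\item There are holomorphic germs $a_1,\dots,a_\mu,a'_1,\dots,a'_\mu$ and a real
number $b$ such that, as $z\to0$ and uniformly in $\arg z$,
\[
\Big|\det\big(I_{a_i\ov{a'_j}u}(z)\big)_{1\le i,j\le\mu}\Big|\asymp|z|^{b}.
\]
Every such determinant of size larger than $\mu$ is flat.
\end{enumerate}
\end{theorem}

We first describe the formal connections which govern $(*)$, then deduce (A), and
then prove the theorem.

Choose a good filtration $F$ of $M$, write $M_0$ for the stalk at the origin, and
put
\[
E=M_0[z,z^{-1}]\,e^{g/z},\qquad E^+=\bigoplus_pz^pF_pM_0\,e^{g/z}.
\]
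The operators $z$, $z\partial_{x_i}$ and $z^2\partial_z$ preserve $E^+$. Define
\[
V^+=\varprojlim_K E^+\Big/\Big(z^KE^++\sum_iz\partial_{x_i}E^+\Big),
\qquad V=V^+[z^{-1}].
\]
The space $V^+/zV^+$ is the quotient of $\gr^FM_0$ by the elements
$\xi_i+\partial_{x_i}g$. It is finite dimensional by the hypothesis on $g$. So
$V^+$ is finite over $\CC[[z]]$, and $V$ is a finite dimensional
$\CC((z))$-vector space with a connection. The map $E\to V$ commutes with
$\partial_z$, kills each $\partial_{x_i}E$, and has dense image. Since
$M_0=\sum_I\partial_x^I\cO_{X,0}u$, integration by parts shows that the classes of
the $aue^{g/z}$, $a\in\cO_{X,0}$, span $V$. We define $E'$, $E'^+$, $V'^+$, $V'$
in the same way from $M'$ and $e^{-g/z}$.

We shall also let the phase vary. For $y$ in a small ball $Y\subset\CC^n$, put
$g_y=g+y\cdot x$. The map $(x,y)\mapsto(x,-dg_y(x))$ identifies $X\times Y$ with
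an open subset of $T^*X$. After shrinking $X$ and $Y$, the preimage of $\Lambda$
is finite over $Y$. Let $\cG$ be the coherent sheaf on $X\times Y$ defined by
$\gr^FM$. Repeat the construction of $E^+/(z^KE^++\sum z\partial_{x_i}E^+)$ with
sheaves on $X\times Y$ and the phase $g_y$, and call the result $\cV_K$. Modulo
$z$, the commuting operators $z\partial_{x_i}$ become the elements
$\xi_i+\partial_{x_i}g+y_i$. These form a regular sequence, thanks to the
variables $y_i$. Therefore
\begin{equation}\label{eq:gr}
z^j\cV_K/z^{j+1}\cV_K\simeq\cG\qquad(0\le j<K).
\end{equation}
The direct images of $\cG$ and $\cV_K$ on $Y$ are thus $\cO_Y$-coherent. The
operators $z\partial_{y_i}$ and $z^2\partial_z$ act on $\cV_K$.

\begin{lemma}\label{lem:dim}
We have $\dim V=\mu$ and $\dim V'=\mu'$.
\end{lemma}

\begin{proof}
Let $\cV$ be the inverse limit of the stalks of the $\cV_K$ at $(0,0)$. By
\eqref{eq:gr}, it is a finite module over $\cO_{Y,0}[[z]]$ without $z$-torsion,
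and $\cV/z\cV=\cG_{(0,0)}$. Localizing at the prime $(z)$, we see that its generic
rank is that of $\cG_{(0,0)}$ over $\cO_{Y,0}$, which is $\mu$.

The module $\cV[z^{-1}]$ has a connection in $y$, so its Fitting ideals are stable
under the $\partial_{y_i}$. A nonzero stable ideal is the unit ideal. Indeed, its
intersection with $\cO_{Y,0}[[z]]$ reduces modulo $z$ to a nonzero stable ideal of
$\cO_{Y,0}$, and so contains a unit. Hence the fibre of $\cV[z^{-1}]$ at $y=0$,
which is $V$, has dimension $\mu$. The proof for $V'$ is the same.
\end{proof}

Let $\cA$ be the ring of germs of $C^\infty$ functions on a punctured disc all of
whose derivatives have moderate growth, and $\cA^\flat$ the ideal of flat germs.
By Borel's lemma, $\CC((z))$ and $\CC((\ov z))$ act on $\cA/\cA^\flat$. Put
$I(me^{g/z},m'e^{-g/z})=I_{\kappa(m,m')}$, and extend $I$ sesquilinearly to
$E\times E'$.

\begin{lemma}\label{lem:pair}
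\begin{enumerate}
\item There is $c_0\ge0$ such that $I=O(|z|^{-c_0})$ on $E^+\times E'^+$. The same
$c_0$ works at all points near the origin and for all phases.
\item Modulo $\cA^\flat$, the pairing $I$ is independent of $\chi$. It comes from
a sesquilinear pairing $V\times V'\to\cA/\cA^\flat$, compatible with $\partial_z$
in the first argument and with $\partial_{\ov z}$ in the second.
\end{enumerate}
\end{lemma}

\begin{proof}
Using generators of the two filtrations, we find $c_0$ such that the distributions
in $\kappa(F_pM,F_{p'}M')$ have order at most $p+p'+c_0$. This gives (1).

Let $m$ be a section of $M$ near a point $x$ with $dg(x)\notin\Char M$. It is
killed by an operator $P$, say of order $d$, whose symbol does not vanish at
$(x,-dg(x))$. The operator $z^de^{g/z}Pe^{-g/z}$ kills $\nu=me^{g/z}$, and modulo
$z$ it is an invertible function. Thus
\begin{equation}\label{eq:nonchar}
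\nu=zR\nu\quad\text{near $x$, for some }R\in\cD_X[z].
\end{equation}
Iterating \eqref{eq:nonchar} and transposing $R^K$, we see that a test function
supported near $x$ gives a flat integral. So $I$ is independent of $\chi$ modulo
$\cA^\flat$. For the same reason it is flat on $\partial_{x_i}E\times E'$ and on
$E\times\partial_{x_i}E'$, since $d\chi$ vanishes near $0$.

An element of $E$ whose class lies in the image of $z^KV^+$ belongs to
$z^KE^++\sum\partial_{x_i}E$. By (1), it pairs with $E'^+$ to
$O(|z|^{K-c_0})$. The same holds with the arguments exchanged. Choose bases of $V$
and $V'$ coming from $E$ and $E'$, and extend $I$ sesquilinearly from these bases.
Truncating the coordinates of a vector, we see from the last estimate that this
extension agrees with $I$ on $E\times E'$. Compatibility with the derivations
holds on $E\times E'$, hence everywhere.
\end{proof}

\begin{corollary}\label{cor:WF}
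For any holonomic distribution $u$ on a complex manifold $X$,
\[
\WF(u)=\WF_A(u)=\Char(\cD_Xu)\smallsetminus T^*_XX .
\]
The modules $\cD_Xu$ and $\cD_X\ov u$ have the same characteristic cycle.
\end{corollary}

\begin{proof}
We take Theorem~\ref{th:main} for granted. The inclusions
$\WF(u)\subset\WF_A(u)\subset\Char M$ are the usual microlocal elliptic regularity
\cite[Ch.~VIII]{Ho}.

Let $(0,\xi_0)\in\Lambda$. The projectivized tangent cone of $\Lambda$ at this
point has dimension $n-1$. The Lagrangian subspaces containing a given line have
codimension $n$ in the Lagrangian Grassmannian. So a generic Lagrangian subspace
meets the tangent cone only at $0$. Hence, for a generic quadratic form $Q$, the
function $g=\xi_0\cdot x+Q(x)$ satisfies the hypothesis of the theorem. At a
smooth point of $\Lambda$ the intersection is transverse, and the equality
$\mu=\mu'$ gives the equality of the cycles.

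Suppose now that $\xi_0\ne0$ and $(0,\xi_0)\in\Char M$, so that $\mu>0$. On the
ray $1/z=-it$, $t\to+\infty$, we have
$I_v=\langle v,\chi e^{-2it\re g}\rangle$. If $(0,\xi_0)$ were not in $\WF(u)$,
all the functions $I_{a_i\ov{a'_j}u}$ would decrease rapidly on this ray. This
contradicts part (2) of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By the Levelt--Turrittin theorem (see \cite{Ma91}), after a ramification $z=w^q$
the spaces $V$ and $V'$ have bases made of blocks $e_\varphi$ and $e'_\psi$, with
$\varphi,\psi\in w^{-1}\CC[w^{-1}]$, such that
\[
w\partial_we_\varphi=(w\varphi'+A_\varphi)e_\varphi,\qquad
w\partial_we'_\psi=(-w\psi'+A'_\psi)e'_\psi .
\]
Here the blocks are column vectors, and $A_\varphi$, $A'_\psi$ are constant
matrices whose eigenvalues have real part in $[0,1)$. Let $G_{\varphi\psi}$ be the
corresponding block of the matrix of $I$.

\begin{lemma}\label{lem:normal}
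If $\varphi\ne\psi$, then $G_{\varphi\psi}$ is flat. Up to a flat matrix,
$G_{\varphi\varphi}=e^{\varphi-\ov\varphi}|w|^{2A_\varphi}C_\varphi$, where
$C_\varphi$ is constant and $A_\varphi C_\varphi=C_\varphi A'^*_\varphi$.
\end{lemma}

\begin{proof}
On the universal cover of the punctured disc, put
\[
\Gamma=e^{\ov\varphi-\varphi}\,w^{-A_\varphi}\,G_{\varphi\psi}\,\ov w^{\,-A'^*_\psi}.
\]
It has moderate growth on every sector of finite opening. Up to flat terms,
$\partial_w\Gamma=0$ and $\partial_{\ov w}\Gamma=\ov{(\varphi'-\psi')}\,\Gamma$.

Suppose that $\varphi\neq\psi$ and that $\Gamma=O(|w|^a)$ on all such sectors. By
the first equation and Cauchy's estimate on discs of radius $|w|/2$, we have
$\partial_{\ov w}\Gamma=O(|w|^{a-1})$. As $|\varphi'-\psi'|\ge c|w|^{-2}$, the
second equation gives $\Gamma=O(|w|^{a+1})$. So $\Gamma$ is flat.

If $\varphi=\psi$, then $d\Gamma$ is flat, so $\Gamma$ is a constant $C_\varphi$
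plus a flat matrix. Since $G_{\varphi\varphi}$ is single valued,
$e^{2\pi iA_\varphi}C_\varphi=C_\varphi e^{2\pi iA'^*_\varphi}$. By the
normalization of the eigenvalues, this implies
$A_\varphi C_\varphi=C_\varphi A'^*_\varphi$.
\end{proof}

Part (1) follows from Lemmas~\ref{lem:pair} and~\ref{lem:normal}. Suppose that
every $C_\varphi$ is square and invertible. Then $\mu=\mu'$ by
Lemma~\ref{lem:dim}. Moreover, the matrix $G$ of $I$ in arbitrary bases of $V$ and
$V'$ satisfies
\begin{equation}\label{eq:det}
|\det G|\asymp|z|^{\re(\rho+\rho')},
\end{equation}
where $\rho$ and $\rho'$ are the residues of the traces of the matrices of
$\partial_z$ in these bases. Indeed, the analogous formula in the variable $w$
holds in the normal bases, and a change of basis whose determinant has valuation
$l$ multiplies both sides by a quantity of size $|w|^l$. Taking bases of the form
$a_iue^{g/z}$ and $a'_j\ov ue^{-g/z}$ gives the first claim of (2). The second
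claim holds because $I$ factors through spaces of dimension $\mu$.

By symmetry, it remains to prove that $C_\varphi$ has no left kernel. Assume that
it has one. This kernel is stable under $A_\varphi$, so it contains an
eigenvector, with eigenvalue $\alpha$ say. This eigenvector gives a nonzero
$h\in V\otimes\CC((w))$ such that $w\partial_wh=(w\varphi'+\alpha)h$ and
$I(h,V')\subset\cA^\flat$.

On $Z=X\times\Delta$, where $\Delta$ is a disc with coordinate $w$, consider the
holonomic modules
\begin{align*}
N&=\big(\cO_Z[w^{-1}]\otimes_{\cO_X}M\big)\,e^{g/w^q-\varphi}\,w^{-\alpha},\\
N'&=\big(\cO_Z[w^{-1}]\otimes_{\cO_X}M'\big)\,e^{-g/w^q+\varphi}\,w^{-\ov\alpha}.
\end{align*}
We ramify and twist $E,E',V,V'$ and $I$ in the same way, and keep their names.
\emph{Now $h$ is horizontal.} The map $E\to V$ extends to the stalk of $N$ at the
origin, by expanding in powers of $w$. For any section $\nu$, it sends
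$\cO_Z\nu$ into a lattice. The pairing $\kappa$ induces a pairing of $N$ and $N'$
with values in the moderate distributions $\Db_Z[w^{-1}]$. The latter is
nondegenerate on $w\ne0$, as one sees on the slices where $w$ is constant.

Let $\fo$ be the local ring of $\CC[s]$ at $s=0$, and put
$N_s=N\otimes\fo\,w^s$. Choose generators $\nu_j$ of $N$ over $\cD_Z[w^{-1}]$.
They satisfy Bernstein equations \cite{Ka78}
\[
b(s)\nu_jw^s\in\cD_Z[s]\,\nu_jw^{s+1},\qquad b\ne0 .
\]
So the module $\sum_j(\cD_Z\otimes\fo)\,\nu_jw^{s+L}$ equals $N_s$ for $L\ll0$,
and equals a fixed submodule $B$ for $L\gg0$. The quotient $\Psi=N_s/B$ is killed
by a power of $s$. It is holonomic and supported on $w=0$. Define $N'_s$, $B'$ and
$\Psi'$ likewise.

For $\nu\in N$ and $\nu'\in N'$, the family $\kappa(\nu,\nu')|w|^{2s}$ of
distributions on $Z$ is defined for $\re s\gg0$. It extends meromorphically, by
the Bernstein equations. Treating $s$ as real, we get a pairing $\kappa_s$ of
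$N_s$ and $N'_s$. It is holomorphic at $s=0$ if one argument lies in $B$ or $B'$,
because $L$ can be taken as large as we like. Its polar part at $s=0$ is therefore
a pairing of $\Psi$ and $\Psi'$.

\begin{lemma}\label{lem:Mellin}
The polar part of $\kappa_s$ has no left kernel in $\Psi$.
\end{lemma}

\begin{proof}
Let $\nu\in N_s$ be such that $\kappa_s(\nu,\nu')$ is holomorphic at $s=0$ for all
$\nu'$. Choose $K$ with $s^K\Psi=0$. Put $N_K=N_s/s^KN_s$ and
$N'_K=N'_s/s^KN'_s$. These modules are holonomic, and $w$ acts bijectively on
them. Expand $|w|^{2s}$ in powers of $s$ and take the coefficient of $s^{K-1}$.
This gives a pairing of $N_K$ and $N'_K$ with values in $\Db_Z[w^{-1}]$, which is
nondegenerate on $w\ne0$.

Let $T=C_{\ov Z}(\ov{N'_K})$. The pairing defines a morphism $N_K\to T[w^{-1}]$.
By Theorem~\ref{th:dual}, it is an isomorphism on $w\neq0$. Both sides are
holonomic and localized along $w=0$, so it is an isomorphism everywhere.

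By hypothesis, the coefficient of $s^{K-1}$ in $\kappa_s(\nu,\nu')$ is a
distribution on $Z$ that depends only on the class of $\nu'$ in $N'_K$. It defines
a section of $T$, whose image in $T[w^{-1}]=N_K$ is the class of $\nu$. Now $N'_K$
has no nonzero submodule supported on $w=0$. By Theorem~\ref{th:dual}, $T$ has no
nonzero quotient supported there. So the composite $T\to N_K\to\Psi$ vanishes, and
$\nu\in B$.
\end{proof}

The operator $R$ of \eqref{eq:nonchar} involves no derivative in $w$. So
\eqref{eq:nonchar} shows that $\Psi=0$ near each point $(x,0)$ with $x\neq0$, and
similarly for $\Psi'$. By Kashiwara's lemma,
\[
\Psi=\CC[\partial_x,\partial_w]\otimes W,\qquad
\Psi'=\CC[\partial_x,\partial_w]\otimes W',
\]
where $W$ and $W'$ are the finite dimensional subspaces killed by $x$ and $w$. On
$W\times W'$, the polar coefficients of $\kappa_s$ are multiples of the Dirac
mass. Lift a basis of $W'$ to elements $\nu'_1,\dots,\nu'_l$ of $E'[s]w^s$. This
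is possible because the tails of power series in $w$ lie in $B'$. Let $\chi_1(w)$
be a cutoff function equal to $1$ near $0$, and test $\kappa_s$ on $\chi\chi_1$.
Lemma~\ref{lem:Mellin} then gives the following statement.
\begin{quote}
$(\dagger)$ If $\nu\in E$ and the class of $\nu w^s$ in
$\Psi/(\sum\partial_{x_i}\Psi+\partial_w\Psi)\simeq W$ is nonzero, then one of the
integrals $\int I(\nu,\nu'_i)\,|w|^{2s}\chi_1\,dw\,d\ov w$ has a pole at $s=0$.
\end{quote}

By the normal form, $V$ has a direct summand $U\otimes\CC((w))$, as a connection,
such that $h\in U$ and $w\partial_w$ acts on $U$ by a nilpotent endomorphism
$\mathsf n$. For $\nu\in N$, let $\nu_{-1}\in U$ be the coefficient of $w^{-1}$ in
the projection of its class to this summand. Define an $\fo$-linear map on the
stalk of $N_s$ by
\[
r(\nu w^s)=(s+\mathsf n)^{-1}\nu_{-1}\ \in\ U\otimes(\CC(s)/\fo).
\]
It kills $\partial_{x_i}N_s$. It kills $\partial_wN_s$, because the coefficient of
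$w^{-1}$ in a derivative is $(s+\mathsf n)$ applied to an element of
$U\otimes\fo$. It kills $\cO_Z\nu_jw^{s+L}$ for $L\gg0$, since $\cO_Z\nu_j$ maps
into a lattice. Hence it kills $B$, and it factors through
$\Psi/(\sum\partial_{x_i}\Psi+\partial_w\Psi)$.

Choose $\nu\in E$ whose class is congruent to $w^{-1}h$ modulo $w^K$ times a fixed
lattice. For $K$ large, $r(\nu w^s)=h/s\ne0$, so $(\dagger)$ applies. But $h$
pairs with $V'$ to flat functions. Hence $I(\nu,\nu'_i)=O(|w|^{K-c})$, with $c$
independent of $K$. For $K$ large, all the integrals in $(\dagger)$ are
holomorphic at $s=0$. This contradiction proves the theorem.
\end{proof}

\section{Application to the Sobolev filtration}\label{sec:Sob}

We keep $u$, $M$ and $M'$. By Corollary~\ref{cor:WF}, we now have
$\Lambda=\Char M=\Char M'$. For real $s$, put
\[
M^s=\{v\in M\mid v\in H^s_{\mathrm{loc}}\}.
\]
These are $\cO_X$-submodules of $M$. They decrease with $s$, and a vector field
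maps $M^s$ into $M^{s-1}$.

\begin{theorem}\label{th:Sob}
Let $u$ be a holonomic distribution. Locally on $X$, the following hold.
\begin{enumerate}
\item There is an integer $c$ such that, for all integers $k\ge0$,
\[
F_{k-c}\cD_X\cdot u\ \subset\ M^{-k}\ \subset\ F_{k+c}\cD_X\cdot u .
\]
\item Each $M^s$ is $\cO_X$-coherent, and $M^s=M^{s+\varepsilon}$ for small
$\varepsilon>0$. The jumps of the filtration lie in finitely many classes modulo
$\mathbb Z$.
\end{enumerate}
In particular, $(M^{-k})_{k\ge0}$ is a good filtration of $M$.
\end{theorem}

Thus $Pu$ can be more regular than the order of $P$ suggests, by more than a fixed
amount, only if the equations of $u$ allow one to lower the order of $P$.

Near any point, a holonomic module has a good filtration whose graded module has
all its associated components of dimension $n$ \cite[App.~IV]{Bj93}. We take such
a filtration $F$ on $M$. Locally, any two good filtrations differ by a bounded
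shift.

\begin{lemma}\label{lem:order}
Each point of $\Lambda$ has a neighbourhood $\Omega\subset T^*X$ and a constant
$c_1$ with the following property. Let $v$ be a germ of section of $F_jM$ at a
point $x_1$, whose class in $\gr^F_jM$ has a nonzero germ at a point of $\Omega$
over $x_1$. If $v\in M^{-k}$ with $k\ge0$, then $j\le k+c_1$.
\end{lemma}

\begin{proof}
Choose $g$ as in the proof of Corollary~\ref{cor:WF}, and let $\Omega=X\times Y$
be the chart introduced before Lemma~\ref{lem:dim}. Let $Y^\circ\subset Y$ be the
set over which the direct images of $\cG$, and of its analogue for $M'$, are
locally free. It is the complement of a proper analytic subset, hence connected.

For $y\in Y^\circ$, let $V_y^+$ be the direct sum of the modules $V^+$ attached to
the phase $g_y$ at the finitely many points where $dg_y\in\Lambda$. Define
$V_y'^+$ likewise. By \eqref{eq:gr}, the direct image of $\cV_K$ is locally free
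over $\cO_{Y^\circ}[z]/z^K$. Its fibre at $y$ is $V^+_y/z^KV^+_y$, so $V_y^+$ is
free of rank $\mu$.

We claim that the residue $\rho(y)$ of \eqref{eq:det}, computed in a basis of
$V_y^+$, is constant. In a local basis of the direct image of $\cV_3$, let
$A=A_0+A_1z+A_2z^2$ be the matrix of $z^2\partial_z$, and let $D$ be that of
$z\partial_{y_i}$. Then $\rho=\tr A_1$. Taking traces in the relation
$[z^2\partial_z,z\partial_{y_i}]=z\cdot z\partial_{y_i}$ gives
\[
z^2\partial_z\tr D-z\partial_{y_i}\tr A\equiv z\tr D\pmod{z^3}.
\]
The coefficient of $z^2$ reads $\partial_{y_i}\tr A_1=0$. This proves the claim,
and the same argument applies to $\rho'$.

Let $G_y$ be the matrix of $I$ in bases of $V^+_y$ and $V'^+_y$. It is block
diagonal, with one block for each point. By Lemma~\ref{lem:pair}, \eqref{eq:det}
and Cramer's rule,
\[
G_y^{-1}=O(|z|^{-c_2}),\qquad c_2=\re(\rho+\rho')+(\mu-1)c_0 .
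\]
The exponent $c_2$ does not depend on $y$, although the implied constant may.

Now take $v$ as in the statement. By the choice of $F$, the stalks of $\cG$ are
torsion free over $\cO_Y$. So there are points $(x,y)$, with $x$ arbitrarily close
to $x_1$ and $y\in Y^\circ$, at which the symbol of $v$ is nonzero in
$\cG_{(x,y)}/\mathfrak m_y\cG_{(x,y)}$. At such a point, the class of
$\nu=z^jve^{g_y/z}$ in $V^+$ is not divisible by $z$. Let $\nu'_i\in E'^+$ lift a
basis of $V'^+$ at that point. The bound for $G_y^{-1}$ gives
\[
\max_i|I(\nu,\nu'_i)|\ge\delta|z|^{c_2}
\]
for some $\delta>0$ and all small $z$.

On the other hand, $F_pM'\subset F_{p+c_3}\cD_X\cdot\ov u$ for a fixed $c_3$. So
for $m'\in F_pM'$, the distribution $\kappa(v,m')$ has the form $\ov Qv$ with $Q$
of order at most $p+c_3$. It lies in $H^{-k-p-c_3}$ near $x$. The norm of
$\chi e^{g_y/z-\ov g_y/\ov z}$ in $H^{k+p+c_3}$ is $O(|z|^{-k-p-c_3})$. Therefore
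$I(\nu,\nu'_i)=O(|z|^{j-k-c_3})$, and so $j\le k+c_2+c_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Sob}]
(1) The first inclusion holds because $u$ has locally finite order. For the
second, work over a compact neighbourhood of a point, and cover the unit covectors
of $\Lambda$ by finitely many sets $\Omega$ as in Lemma~\ref{lem:order}. Let $v$
be a nonzero germ of $M^{-k}$, and let $j$ be minimal with $v\in F_jM$. If the
symbol of $v$ is nonzero at some unit covector, the lemma bounds $j-k$. Otherwise
the symbol lies in the largest submodule of $\gr^FM$ supported on the zero
section. That submodule is $\cO_X$-coherent, so it lives in bounded degrees, and
$j$ is bounded.

(2) By (1), it suffices to treat $M^s\cap F_KM$ for each $K$. Compactify the space
$\CC^n$ of the variable $\xi$ into $\mathbb P^n$. For sections $v,v'$ of $M$ and
$\re\sigma\gg0$, consider on $X\times X\times\mathbb P^n$ the current
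\[
\zeta_\sigma(v,v')=v(x)\,\ov{v'(x')}\;
e^{(x-x')\cdot\xi-\ov{(x-x')\cdot\xi}}\;(1+|\xi|^2)^{-\sigma}\,d\xi\,d\ov\xi .
\]
For test functions $\chi,\chi'$ on $X$ and $\eta$ on $\mathbb P^n$, we have
\begin{equation}\label{eq:zeta}
\big\langle\zeta_\sigma(v,v'),\chi(x)\ov{\chi'(x')}\eta(\xi)\big\rangle
=\int\widehat{\chi v}\ \ov{\widehat{\chi'v'}}\ \eta\,
(1+|\xi|^2)^{-\sigma}\,d\xi\,d\ov\xi ,
\end{equation}
where the hat denotes the Fourier transform. For $\eta=1$, this is a scalar
product defining $H^{-\sigma}$.

Near the hyperplane at infinity, with local equation $w=0$, the weight
$(1+|\xi|^2)^{-\sigma}$ is $|w|^{2\sigma}$ times a power of a smooth positive
function. The rest of $\zeta_\sigma$ comes, up to a smooth volume form, from a
section of the holonomic module
\[
(M\boxtimes M'\boxtimes\cO_{\mathbb P^n})[w^{-1}]\,e^{(x-x')\cdot\xi}.
\]
The discussion before Lemma~\ref{lem:Mellin} applies to this module, at any value
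of $\sigma$. So $\zeta_\sigma$ extends meromorphically, with poles in finitely
many classes modulo $\mathbb Z$ that do not depend on $v,v'$. At each pole the
order is bounded, so each polar coefficient, taken without the smooth factor,
factors through a holonomic quotient of the form $N_s/s^JN_s$. Hence the leading
polar coefficient of $\zeta_\sigma$ is locally a holonomic distribution times a
fixed smooth nonvanishing density.

The polar coefficients are supported on $x=x'$. Indeed,
$\eta\,(1+|\xi|^2)^{-\sigma}$ is a pseudodifferential symbol, so \eqref{eq:zeta}
is entire when $\chi$ and $\chi'$ have disjoint supports.

Say that a coherent subsheaf $\cS\subset M$ has \emph{type} $(\sigma_0,j)$ if, for
all its local sections $v,v'$, the family $\zeta_\sigma(v,v')$ has no real pole
greater than $\sigma_0$ and has a pole of order at most $j$ at $\sigma_0$. Locally,
$F_KM$ has some type. By Landau's theorem, the abscissa of convergence of
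\eqref{eq:zeta}, for $v=v'$, $\chi=\chi'$ and $\eta=1$, is a singular point if it
is finite. Therefore
\begin{equation}\label{eq:Landau}
\cS\subset M^{-\sigma}\quad\text{for all }\sigma>\sigma_0 .
\end{equation}

Assume that $j\ge1$. Let $R(v,v')$ be the coefficient of $(\sigma-\sigma_0)^{-j}$,
and let $v_1,\dots,v_r$ generate $\cS$. The vectors $(R(v_i,v_l))_l$, for
$1\le i\le r$, generate a coherent $\cO$-module $\mathcal R$ on
$X\times X\times\mathbb P^n$. Indeed, after division by the smooth factor, they
lie locally in a holonomic submodule of $\Db^r$. The support of $\mathcal R$ is
proper over the first factor $X$. By Grauert's theorem, its direct image on $X$ is
coherent. The map $v\mapsto(R(v,v_l))_l$ from $\cS$ to this direct image is
$\cO_X$-linear. So its kernel $\cS'$ is coherent, and it has type
$(\sigma_0,j-1)$.

We claim that $\cS\cap M^{-\sigma_0}\subset\cS'$. Let $v$ be a germ in the left
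side, let $v'\in\cS$, and let $\chi,\chi'$ have small support. As $\sigma$
decreases to $\sigma_0$, the $H^{-\sigma}$-norm of $\chi v$ stays bounded, and
that of $\chi'v'$ is $O((\sigma-\sigma_0)^{-j/2})$. By the Cauchy--Schwarz
inequality, \eqref{eq:zeta} is $O((\sigma-\sigma_0)^{-j/2})$ for every $\eta$.
Products $\chi\ov{\chi'}\eta$ span a dense space of test functions. Hence
$R(v,v')=0$, which proves the claim.

After $j$ such steps we obtain a coherent subsheaf $\cS''\subset\cS$ that contains
$\cS\cap M^{-\sigma_0}$ and has no pole at $\sigma_0$. It then has type
$(\sigma_1,j_1)$ for some $j_1$, where $\sigma_1<\sigma_0$ is the next possible
real pole. By \eqref{eq:Landau},
\[
\cS\cap M^{-\sigma}=\cS''\qquad\text{for }\sigma_1<\sigma\le\sigma_0 .
\]
Starting from $F_KM$ and descending through the possible poles, which form a
discrete set, we obtain (2).
\end{proof}

\begin{remark}[Multiplier ideals]
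Let $f$ be holomorphic and let $\lambda>0$ be less than its log canonical
threshold. For $u=|f|^{-2\lambda}$, the sheaf $M^0\cap\cO_Xu$ is
$\mathcal J(f^{2\lambda})\,u$, where $\mathcal J$ denotes the multiplier ideal.
Part (2) of the theorem thus extends the coherence of these ideals, and the
discreteness of their jumps, to every Sobolev order and every holonomic
distribution. The argument above by positivity of a leading polar coefficient has
a counterpart for $|f|^{2s}$ in \cite{DLY}. Our proof gives no explicit value for
the constant $c$ in part (1).
\end{remark}

\end{document}
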